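\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\area}{\operatorname{area}}
\begin{document}

\title[Exponential Julia sets of positive area]{Nowhere dense Julia sets of positive area in the exponential family}
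\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
The escaping set of the function $\lambda e^z$ always has zero area. We show that there are nevertheless parameters $\lambda$ for which the Julia set is nowhere dense and has positive area.
\end{abstract}
\maketitle

\section{Introduction and results}\label{sec1}

The \emph{Fatou set} $F(f)$ of a transcendental entire function $f$ is the largest open set on which the iterates $f^n$ form a normal family. Its complement, the \emph{Julia set} $J(f)$, is either nowhere dense or equal to $\C$. The \emph{escaping set} $I(f)$ is the set of $z$ with $f^n(z)\to\infty$. Background on these sets can be found in~\cite{B93}.

The study of their size began with McMullen \cite{M87}. He proved that the Julia set of $\sin(az+b)$ has positive area, and that $J(\lambda e^z)$ has Hausdorff dimension~$2$ but zero area if there is an attracting cycle. Eremenko and Lyubich \cite{EL} showed that $I(\lambda e^z)$ has zero area for every~$\lambda$. Finer results in terms of gauge functions are due to Peter~\cite{P}. The positive area in the sine family, and in later generalizations such as~\cite{AB}, comes from escaping points.

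It is natural to ask which orbits carry the measure of a Julia set. For exponential functions with an attracting cycle the rapidly escaping points dominate; see~\cite{KU,UZ}. Bergweiler and Peter \cite{BP} showed that for other functions, and for suitable gauges, the slowly escaping points can dominate.

For area, the question in the exponential family is whether a nowhere dense Julia set is always a null set. A parabolic cycle can be treated much like an attracting one, and with a Cremer cycle the Julia set is the plane. Thus the question concerns functions with a Siegel disk. We show that the answer is negative.

\begin{thmintro}\label{thm1}
There exists $\lambda\in\C\setminus\{0\}$ such that $J(\lambda e^z)$ is nowhere dense and has positive area.
\end{thmintro}

By \cite{EL}, almost all points of such a Julia set are non-escaping.

For quadratic polynomials the corresponding result is the theorem of Buff and Ch\'eritat \cite{BC}; see \cite{AL,QQ} for further examples. It yields transcendental examples by means of quadratic-like restrictions. It says nothing about $\lambda e^z$, which has no critical point.

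To state a more precise result we use the function
\[
f_\theta(z)=1-\exp\left(-e^{2\pi i\theta}z\right),
\]
which is affinely conjugate to $\lambda e^z$ with $\lambda=\exp(2\pi i\theta-e^{2\pi i\theta})$. An irrational number $\theta\in(0,1)$ determines integers $a_m\geq2$, its \emph{entries}, by
\begin{equation}\label{1a}
\alpha_0=\theta,\qquad \frac1{\alpha_m}=a_m-\alpha_{m+1},\qquad 0<\alpha_{m+1}<1.
\end{equation}

\begin{thmintro}\label{thm2}
There exists $A\geq 3$ with the following property. Every finite sequence of integers not less than $A$ is the initial sequence of entries of uncountably many $\theta$ for which $f_\theta$ has a Siegel disk at $0$ and $J(f_\theta)$ has positive area.
\end{thmintro}

Theorem~\ref{thm1} follows at once.

We outline the proof. The general plan is that of Douady, Buff and Ch\'eritat~\cite{BC}. The sequence $(a_m)$ contains long runs of the number $A$ and occasional huge entries. A huge entry cuts deep fjords into the Siegel disk, and one has to show that most points of these fjords return to the part of the Siegel disk close to its boundary. In \cite{BC} this rests on McMullen's density theorem \cite{M98} and on the control of the critical orbit obtained by Inou and Shishikura~\cite{IS}. The latter was extended to critical points of any finite order by Ch\'eritat~\cite{C}. Neither result applies here. In fact, exponential Siegel disks of bounded type are unbounded~\cite{H}, and even the accessibility of $\infty$ from them was established only recently~\cite{FYZ}.

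In section~\ref{sec2} we recall the theory of parabolic fixed points. In section~\ref{sec3} we obtain the bounds that we need for the renormalizations of $f_\theta$, in the sense of Yoccoz \cite{Y} and Shishikura~\cite{S98}. We do so by continuing inverse branches in the plane of $f_\theta$ itself.

The main difficulty is that these bounds concern compact sets, while the singular orbit goes arbitrarily far into a logarithmic tract of each renormalization. It is dealt with in section~\ref{sec4}. There we show that, after a suitable block of entries, a long part of the tract is bounded and has a tail of small diameter. In section~\ref{sec5} we pass to a limit in which the tail ends in a point and apply the Lebesgue density theorem. Limits of this kind are similar to the towers in~\cite{M98}. Theorem~\ref{thm2} is proved in section~\ref{sec6}.

\section{Parabolic fixed points}\label{sec2}

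We put $\e(w)=e^{2\pi iw}$ and write $x\equiv y$ if $x-y\in\Z$. The \emph{height} of a point is its imaginary part, and $\Hp(y)=\{w\colon\Ima w\geq y\}$. The open disk of radius $r$ about $x$ is $D(x,r)$. The hyperbolic length of a path $\gamma$ in $\Sigma=\C\setminus\Z$ is denoted by $\ell(\gamma)$. The letters $C$ and $c$ stand for positive constants which may change from line to line.

The following class is a variant of one introduced by Shishikura~\cite{S98}. Let $\cK$ be the set of non-injective holomorphic functions $h\colon U\to\C$, with $U$ a domain containing $0$, such that
\begin{itemize}
\item $h(z)=z+O(z^2)$, and $h$ has no zero other than $0$;
\item $h$ is a covering over $\C\setminus\{0,1\}$;
\item each component of $h^{-1}(D(1,1))$ is mapped either conformally onto $D(1,1)$ or as a universal covering onto $D(1,1)\setminus\{1\}$.
\end{itemize}
The corresponding inverse branches are called \emph{regular} and \emph{logarithmic}. A branch which is only known to continue finitely many times around $1$ is called logarithmic if the branches so obtained are distinct. The function $1-e^{-z}$ belongs to $\cK$ once its zeros other than $0$ are removed from its domain. Convergence to $h\in\cK$ means locally uniform convergence in~$U$.

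\begin{lemma}\label{l21}
Let $h_n$ be locally univalent functions on open sets containing a fixed disk about $0$. Suppose that $h_n$ vanishes exactly at $0$ and that $h_n'(0)\to1$. Suppose that, for every path in $\C\setminus\{0,1\}$ starting near $0$ and all large $n$, the branch of $h_n^{-1}$ fixing $0$ continues along the path. Suppose finally that the branches so obtained near $1$ are regular or logarithmic, and that the one obtained along the segment $(0,1)$ is logarithmic. Then a subsequence of $(h_n)$ converges to a function in $\cK$. In particular, $\cK$ is compact.
\end{lemma}

\begin{proof}
Regard the inverse of $h_n$ as a function $k_n$ on a part of the universal cover of $\C\setminus\{0,1\}$. It is univalent on disks. By Koebe's distortion theorem a subsequence converges to a locally univalent function $k$ omitting~$0$.

If $k(x)=k(x')$, then $k_n(x_n)=k_n(x')$ for some $x_n\to x$. Applying $h_n$ we see that $x_n$ and $x'$ have the same projection. Hence, for large $n$, we have $x_n=x$, and $k_n$ defines the same branch at $x$ and $x'$. Thus $k$ is the inverse of a covering. A branch of $k$ which returns to itself after some turns around $1$ is a limit of regular branches and so is regular. The branch along $(0,1)$ is not of this kind.
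\end{proof}

\begin{lemma}\label{l22}
Let $h\in\cK$. Then $h''(0)\neq0$, and the inverse $\psi$ of the attracting Fatou coordinate can be normalized so that it is univalent for $\Rea w>-1$ and $\psi(0)=1$. Its image lies in a simply connected domain $\cB\subset U\setminus\{0\}$ such that $h\colon\cB\to\cB\setminus\{1\}$ is a universal covering. The Fatou coordinate $\psi^{-1}$ extends holomorphically to $\cB$.
\end{lemma}

\begin{proof}
For any attracting petal, $\psi$ is defined on a right half-plane and satisfies $\psi(w+1)=h(\psi(w))$. As long as $\psi$ omits $1$ it extends one unit to the left by lifting. It remains univalent by the functional equation. Since it omits $0$, it cannot become entire, and so it takes the value~$1$. Thus every petal attracts the orbit of $1$. Hence there is only one petal, and $h''(0)\ne0$.

Let $\cB_0=\psi(\{\Rea w>-1\})$ and let $\cB_{j+1}$ be the component of $h^{-1}(\cB_j)$ containing $\cB_j$. If $h\colon\cB_1\to\cB_0$ were conformal, then $\psi$ would again extend to~$\C$. So $\cB_1$ is a universal cover of $\cB_0\setminus\{1\}$. Inductively, $\cB_{j+1}$ is a universal cover of $\cB_j\setminus\{1\}$. Take $\cB=\bigcup_j\cB_j$.
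\end{proof}

The next lemma collects standard facts about perturbed Fatou coordinates; see \cite{S98,S00}.

\begin{lemma}\label{l23}
There exist $H_0>0$, an integer $N$ and a neighborhood $\cN$ of $\cK$ with the following property. Let $h\in\cN$ and $h'(0)=\e(\alpha)$, where $1/\alpha=a-\alpha'$ with a large integer $a$ and $0<\alpha'<1$. Put
\begin{align*}
\Omega&=\{w\colon|\arg(w-N)|<2\pi/3,\ |\arg(a-N-w)|<2\pi/3\},\\
\Pi&=\{w\colon N+1<\Rea w<a-N-1\}.
\end{align*}
Then there is a locally univalent $\ph\colon\Omega\to\Hp(H_0)$, depending continuously on $h$, such that the following holds with $\psi=\e\circ\ph$.
\begin{enumerate}
\item[(a)] $\psi(w+1)=h(\psi(w))$, and $\psi(l)=h^l(1)$ for integers $l$. Moreover, $\psi$ is injective for $N<\Rea w<a-N$.
\item[(b)] $\psi(w)=\sigma/(1-\e(-\alpha L(w)))$, where $\sigma$ is a fixed point of $h$ with $|\sigma|\asymp\alpha$, and
\[
|L'-1|<\tfrac1{100},\quad L(N+1)=O(1),\quad L(a-N-1)=1/\alpha+O(1).
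\]
\item[(c)] $\ph(w)=\alpha w+\frac{i}{2\pi}\log a+O(1)$ for $\Ima w\geq a$.
\item[(d)] There are univalent maps $E\colon\Hp(H_0)\to\Hp(1)$ and $E^-\colon-\Hp(H_0)\to\C$ which commute with $w\mapsto w+1$ and differ from the identity by $O(1)$, such that $E(w)-w\to\alpha'$ as $\Ima w\to\infty$ and
\[
\ph(w+a)=\ph(E(w))+1\quad\text{or}\quad\ph(w+a)=\ph(E^-(w)),
\]
according as $\Ima w$ or $-\Ima w$ exceeds $C(1+|\Rea w|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemmas~\ref{l21} and~\ref{l22}, $h$ has exactly one further fixed point $\sigma$ near~$0$. Under $p(u)=\sigma/(1-\e(-\alpha u))$ it lifts to $\tilde h(u)=u+1+O(|p(u)|)$ in
\[
\{u\colon|\arg(u-C)|<3\pi/4,\ |\arg(1/\alpha-C-u)|<3\pi/4\}.
\]
We use the following result \cite[\S2]{S00}. If $\tilde h(u)-u-1$ and its derivative are small in such a domain, then there is a univalent $\Phi$ with $\Phi\circ\tilde h=\Phi+1$. It is unique up to an additive constant and depends continuously on $\tilde h$, and $\Phi'$ is close to $1$ far from the boundary.

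The orbit of $1$ enters the image of this domain after a bounded time, at a bounded value of $u$. We normalize $\Phi$ by this orbit and put $L=\Phi^{-1}$ and $\psi=p\circ L$. We choose $\ph$ so that it is bounded at the left end of $\Omega$.

For $\Ima w\geq a/2$ we have $\ph'(w)=O(\alpha)$ and $\ph(w+1)-\ph(w)=\alpha+O(\alpha e^{-\alpha|w|})$. By Cauchy's estimate, this difference equals $\ph'(w+\frac12)+O(\alpha|w|^{-2})$. Integration gives (c), and shows that $\ph(w)-\alpha w$ has a limit.

The function $\Phi(L(w)+1/\alpha)-a$ commutes with $w\mapsto w+1$. Hence it extends to an upper and a lower half-plane. Its inverses are $E$ and $E^-$. The limit just found shows that $E(w)-w\to\alpha'$. So $E(w)-w$ is bounded, which gives the last estimate in (b) and then the bound for $E^-$.

None of this depends on $N$, which we now take large. If $\psi(w)=\psi(w')$, then $L(w')-L(w)\in\Z/\alpha$. For distinct points of the strip in (a) this is excluded by (b) at bounded heights, and by (d) at the other heights.
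\end{proof}

If $h$ tends to a function in $\cK$, then $\psi$ tends to the function of Lemma~\ref{l22}. Along a subsequence, $\psi(\cdot+a)$ tends to the inverse of a repelling Fatou coordinate. A univalent function without zeros in $\{\Rea w>-1\}$ satisfies $|\psi'(w)/\psi(w)|\leq2/(1+\Rea w)$. After shrinking $\cN$ we may therefore assume that $\ph$ extends to $-\frac12\leq\Rea w<a-N$, that it is injective modulo $1$ there, and that
\begin{equation}\label{2a}
\ph(0)=0,\qquad|\ph'(w)|\leq\tfrac34\quad\text{for }-\tfrac12\leq\Rea w\leq\tfrac32.
\end{equation}
We may also assume that $\ph$ can be continued down the line $\Rea w=-1$ and once around $-1$, and that it does not return to the same branch.

We fix $r_0>0$ with $D(0,3r_0)\subset\ph(D(0,\frac14))$ for all $h$, and put $B=\overline{D(0,r_0)}$. We also fix $H_1>H_0$ so large that $E^{-1}$ and $(E^-)^{-1}$ are defined on $\pm\Hp(H_1)$, and that the curve $\ph([0,a/2])$ passes each height between $H_1-1$ and $H_1+1$ only once.

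\section{Renormalization}\label{sec3}

We call $\theta$ \emph{admissible} if $a_m\geq A$ for all $m$. The integer $A$ will be increased finitely many times. Unless we say otherwise, constants do not depend on $A$, $\theta$ or $m$.

Let $f=f_\theta$ and $v_s=f^s(1)$. The singular values of $f^t$ are $v_0,\dots,v_{t-1}$, and over each of them every inverse branch is regular or logarithmic. Put
\[
q_{-1}=0,\quad q_0=1,\quad q_{m+1}=a_mq_m-q_{m-1},\quad\beta_{-1}=1,\quad\beta_m=\alpha_0\cdots\alpha_m.
\]
Then $q_{m+1}\beta_m-q_m\beta_{m+1}=1$, so that
\begin{equation}\label{3a}
1\leq q_{m+1}\beta_m\leq2.
\end{equation}

Let $h_0=f$. If $h_m\in\cN$ has been defined, with $h_m'(0)=\e(\alpha_m)$, let $\ph_m$, $E_m$, $E_m^-$, $\Omega_m$ and $\Pi_m$ be given by Lemma~\ref{l23}. Put
\[
\Psi_0=\e\circ\ph_0,\qquad\Psi_m(w)=\Psi_{m-1}\big(\ph_m(w)+\lfloor a_{m-1}/4\rfloor\big).
\]
Since $\Rea\ph_m$ is bounded on $\Pi_m$, this defines $\Psi_m$ on $\Pi_m$. We call the plane containing $\Pi_m$ \emph{level} $m$.

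We extend $E_m$ by setting $E_m(x)=w$ whenever $|\Rea(w-x)|<a_m/10$ and
\[
f^{q_{m+1}}(\Psi_m(x+l))=\Psi_m(w+l)
\]
for all integers $l$ with $a_m/5\leq\Rea(x+l)\leq a_m/2$. As domain we take the interior of the set of these $x$. We extend $E_m^-$ in the same way, with $a_mq_m$ in place of $q_{m+1}$. Finally, $h_{m+1}$ is defined by $h_{m+1}\circ\e=\e\circ E_m$ and $h_{m+1}(0)=0$.

\begin{prop}\label{p31}
If $A$ is large and $\theta$ is admissible, then $h_m\in\cN$ for all $m$, and the following holds.
\begin{enumerate}
\item[(a)] For $x\in\Pi_m$ and $l\in\Z$ we have $f^{q_m}(\Psi_m(x))=\Psi_m(x+1)$ and
\begin{align*}
f^{q_{m+1}+lq_m}(\Psi_m(x))&=\Psi_m(E_m(x)+l)&&\text{if }\Ima x\geq H_0,\\
f^{(a_m+l)q_m}(\Psi_m(x))&=\Psi_m(E_m^-(x)+l)&&\text{if }\Ima x\leq-H_0,
\end{align*}
whenever the right side is defined.
\item[(b)] If $f^t(\Psi_m(w))=\Psi_m(w')$ with $0\leq t<q_m$, then $t=0$ and $w=w'$.
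\item[(c)] $\Psi_m(l)=v_{t_m+lq_m}$ for integers $l\in\Pi_m$, where $0\leq t_m<q_m$.
\item[(d)] Let $\gamma$ be a path starting in $\Hp(H_1)$ which is covered by a chain of $n$ disks of radius at most $1$ whose doubles lie in $\Sigma$. If $a_m\geq e^{Cn}$, then $E_m^{-1}$ continues along $\gamma$, with values within distance $e^{Cn}$ of $\gamma(0)$. Near an integer the resulting branch is regular or logarithmic. The same holds for $E_m^-$ and $-\Hp(H_1)$.
\end{enumerate}
\end{prop}

\begin{proof}
We have $h_0\in\cN$ for large $A$, and (a)--(c) for $m=0$ are contained in Lemma~\ref{l23}. Let $m\geq1$ and $h_m\in\cN$, and assume the statements for $m-1$.

The first identity in (a), and (c), follow from $\ph_m(w+1)=E_{m-1}(\ph_m(w))$ and $\ph_m(0)=0$. Where $|\Rea w|\leq3a_m$ and $|\Ima w|\geq Ca_m$, the real part of $\ph_m$ is still bounded, so that the formula for $\Psi_m$ makes sense. For $x$ of large height, Lemma~\ref{l23}(d) gives
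\begin{align*}
f^{q_{m+1}+lq_m}(\Psi_m(x))&=f^{q_m-q_{m-1}}(\Psi_m(x+a_m+l-1))\\
&=\Psi_{m-1}\big(\ph_m(x+a_m+l)-1+\lfloor a_{m-1}/4\rfloor\big)\\
&=\Psi_m(E_m(x)+l).
\end{align*}
The second identity in (a) now follows from the identity theorem. The third is obtained in the same way.

For (b), assume first that $t\leq q_m/2$. Write $t=lq_{m-1}+t'$ with $0\leq t'<q_{m-1}$. Then (b) for $m-1$ gives $t'=0$ and $\ph_m(w)+l=\ph_m(w')$. Hence $w=w'$ and $l=0$ by Lemma~\ref{l23}(a). If $t>q_m/2$, then $f^{q_m-t}(\Psi_m(w'))=\Psi_m(w+1)$, which the same argument excludes.

From now on $m=0$ is allowed. Applying $f^{2Nq_m}$ and using (a)--(c), we see that
\begin{equation}\label{3b}
v_s=\Psi_m(w),\quad s\leq q_{m+1}/2,\quad w+2N\in\Pi_m\quad\Longrightarrow\quad w\in\Z.
\end{equation}

To prove (d), let $x_0=E_m^{-1}(\gamma(0))$, where we may assume that $|\Rea\gamma(0)|\leq1$. Let $l$ be an integer with $e^{C'n}\leq l\leq a_m/10$, where $C'$ is a large constant. By (a), near $\gamma(0)$ the function
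\[
k(w)=\Psi_m(E_m^{-1}(w)+a_m-l)
\]
is an inverse branch of $f^{2lq_m-q_{m-1}}$ applied to $\Psi_m(w+l)$. By \eqref{3b} it continues along $\gamma$ and is univalent on the doubled disks. Koebe's distortion theorem yields
\[
|k(w)-k(\gamma(0))|\leq C^n|\Psi_m'(x_0+a_m-l)|,
\]
with $C$ independent of $l$. But $\Psi_m$ is univalent in $D(x_0+a_m-l,l/2)$. By the one quarter theorem, $k$ takes its values in the image of this disk. So $\Psi_m^{-1}\circ k-a_m+l$ is the required continuation; it is an inverse of $E_m$ by the identity theorem. The statement about integers is inherited from the iterates of $f$. The proof for $E_m^-$ is the same.

If $\gamma$ runs down the imaginary axis and once around $0$, then an iterate of $f$ maps $k(w)$ to $\Psi_{m-1}(\ph_m(w-1)+\lfloor a_{m-1}/4\rfloor)$, or to $\e(\ph_0(w-1))$ if $m=0$. Since $\ph_m$ is not single-valued around $-1$, this branch is logarithmic. Now Lemma~\ref{l21} shows that $h_{m+1}\in\cN$ if $A$ is large.
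\end{proof}

By (b), the domains of $E_m$ and $E_m^-$ are disjoint for $m\geq1$. The identities in (a) persist under continuation, as long as the arguments stay in $\Pi_m$.

Let $\theta$ and $m$ vary so that $a_m,a_{m+1}\to\infty$. By the proof above, a subsequence of the functions $h_{m+1}$ converges to some $h\in\cK$, which we call a \emph{parabolic limit}. A strict estimate concerning a bounded number of iterates on a compact set holds for large $A$ if it holds for all parabolic limits. We shall use this repeatedly.

From now on we put $H=\log A$.

\begin{lemma}\label{l32}
\begin{enumerate}
\item[(a)] For each $N'$ there is $H'$ such that, for large $A$, every $x\in\Hp(H')$ with $\e(x)\neq\sigma$ satisfies $x\equiv\ph_m(w)$ for some $w\in\Omega_m$ with $\Rea w<a_m-N'$.
\item[(b)] Let $x$ range over a unit square at height $y\geq C$, where $e^{7y}\leq a_m$. Then these points $w$, for $N'=N+3$, can be taken in two sets of diameter $O(e^{2\pi y})$ on which $|\Ima w|<a_m/2$ and $\ph_m'=O(e^{-2\pi y})$.
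\item[(c)] Suppose that $\log a_{m+j}\leq2^{j-1}H$ for $1\leq j\leq n-m$. Let $\Delta\subset\Hp(H)$ be a disk of radius at most $1$. Then there is a univalent map $S$ on $\Delta$, composed of integer translations and inverse branches of $\ph_{m+1},\dots,\ph_n$ with values in $\{\Rea w<0\}$, such that
\[
|S'|\geq100^{n-m}\quad\text{and}\quad2^{n-m}\Ima x\leq\Ima S(x)\leq\frac{\beta_m}{\beta_n}\Ima x.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Solve $\sigma/(1-\e(-\alpha_mu))=\e(x)$. The solution is unique modulo $1/\alpha_m$, and we choose it with $|\arg u|\leq0.6\pi<|\arg(u-1/\alpha_m)|$. Both $|u|$ and $|u-1/\alpha_m|$ are large if $\Ima x$ is large. In (b) the smaller of them is comparable to $e^{2\pi y}$. Now (a) and (b) follow from Lemma~\ref{l23}(b), with $w=L^{-1}(u)$.

For (c), consider a disk of radius $r\leq y/50$ with center at height $y\geq\log a$. Translate it by an integer so that its center has real part about $-y/10$. By Lemma~\ref{l23}(c) and Rouch\'e's theorem, $\ph^{-1}$ is univalent there, with derivative at least $ca$, and
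\[
\ph^{-1}(x)=\frac1\alpha\Big(x-\frac{i}{2\pi}\log a+O(1)\Big).
\]
The height is thus multiplied by a factor between $a/2$ and $1/\alpha$. The ratio $r/y$ is replaced by at most $(r+C)/(y-\frac15\log a)$. Since the heights grow geometrically with ratio at least $A/2$, this ratio stays below $1/50$ and we can iterate.
\end{proof}

The following inequality is of the kind studied in \cite{B02,BE}.

\begin{lemma}\label{l33}
There are $H^->H_1$ and $c>0$ such that $\Ima E_m^-(w)\geq\Ima w+c$ for $m\geq1$ and $\Ima w\leq-H^-$.
\end{lemma}

\begin{proof}
We have $E_m^-(w)=w+b+O(e^{2\pi\Ima w})$ with a bounded constant $b$. In a parabolic limit, $E_m^{-1}$ and $(E_m^-)^{-1}$ are univalent in the upper and lower half-plane, respectively. Under $\e$ their images become disjoint simply connected domains containing $0$ and $\infty$, with inner radii $1$ and $e^{-2\pi\Ima b}$. By Gr\"otzsch's inequality the product of these radii is at most $1$, with equality only for two complementary round disks. Equality is impossible since the branch of $E_m^{-1}$ at $0$ is logarithmic. Thus $\Ima b>0$ in every parabolic limit.
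\end{proof}

\section{The orbit of the singular value}\label{sec4}

In this section we write $E=E_m$, $\ph=\ph_{m+1}$ and $a=a_{m+1}$. At level $m$ we consider the sets
\begin{align*}
\cC_m&=\Hp(H_1)\cup\big(\ph(\{w\colon\dist(w,[0,a/2])<\tfrac12\})+\Z\big),\\
U_m&=\{w\colon\Ima w<H_1+1\}\setminus\big(\ph([0,a/2])+\Z\big).
\end{align*}
The domain $U_m$ is simply connected and contains a lower half-plane. Hence the hyperbolic diameter of $\overline{D(0,d)}\setminus\cC_m$ in $U_m$ is at most $C\log d$ for $d\geq2$. Moreover, $E(\cC_m)$ does not meet $D(0,3r_0)+\Z$.

Continuing $\ph$ around $-1$, we define
\[
\tau_m(\zeta)=\ph\big(\ph^{-1}(r_0e^\zeta)-1\big),\quad\text{so that}\quad E(\tau_m(\zeta))=r_0e^\zeta.
\]
To begin with, $\zeta$ lies in a bounded part of the half-plane $\Rea\zeta\leq0$. We say that level $m$ has property $(k,d)$ if $\tau_m$ extends to $\{\Rea\zeta\leq0,\ |\zeta|<k\}$ with $|\tau_m|\leq d$. In that case we denote its image by $T_m$. We use this only when $a_m$ is large compared with $d$. Then $E(\tau_m(\zeta))=r_0e^\zeta$ throughout, and so $T_m\cap\cC_m=\emptyset$. Also, $\tau_m$ is univalent, since it comes from a logarithmic inverse branch of an iterate of $f$, as in the proof of Proposition~\ref{p31}(d).

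Let $\gamma$ be a path in $\Sigma$ from $\Hp(H_1)$ to a point $w$, and let $x$ be obtained by continuing $E_{m+1}^{-1}$ along $\gamma$. For $j\in\Z$ let $\ph^\gamma(w+j)$ be the continuation of $\ph$ down a vertical ray and then along $\gamma+j$. By Lemma~\ref{l23}(d) we have $\ph(x+a+j)\equiv\ph^\gamma(w+j)$ when $-j$ is large. Let $l$ be such that $\Rea(x+l)$ is about $a/2$. Then the $E$-orbit of $\ph(x+l)$ runs, modulo $1$, through the points $\ph^\gamma(w+j)$ and arrives at $\ph(w+l)$. We call this piece of orbit the \emph{passage} of $x$. All but a bounded number of its points lie above any given height, the bound depending on this height and on $\ell(\gamma)$.

In a parabolic limit, $\e(\ph^\gamma(w+j))$ lies in $\cB$ and has Fatou coordinate $w+j$. Moreover, the preimage in $\cB$ of a small disk about $1$ is connected. So for paths of bounded length we have:
\begin{equation}\label{4a}
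\begin{minipage}{0.84\textwidth}
if $\ph^\gamma(w+j)\in D(0,2r_0)+\Z$, then $|w+j|<\frac14$ and $\ph^\gamma\equiv\ph$ near $w+j$, and $\ph^\gamma(w+j-1)\equiv\tau_m(\zeta)$ with $\zeta$ bounded in terms of $\ell(\gamma)$.
\end{minipage}
\end{equation}

Let $G_m(x)=E^{j-1}(\ph(x+a-j))$, with $j$ large and fixed. Then $G_m(x)\equiv\ph^\gamma(w-1)$. The branch $\tau_{m+1}$ is logarithmic, so its passage must go through the singular value $0$. By \eqref{4a}, after adding an integer to $G_m$, we have
\[
G_m\circ\tau_{m+1}=\tau_m\circ\nu_m,\quad\text{where}\quad r_0e^{\nu_m(\zeta)}=\ph(r_0e^\zeta).
\]
By \eqref{2a} there is a constant $c_0$ such that
\begin{equation}\label{4b}
|\nu_m(\zeta)-\zeta|\leq c_0,\qquad\Rea\nu_m(\zeta)\leq\Rea\zeta-\tfrac14,
\end{equation}
and such that the image of $\nu_m$ contains $\{\Rea\zeta\leq-c_0\}$.

\begin{lemma}\label{l41}
There is a constant $C_0$ with the following property. Let $d\geq2$ and let $a_m$ and $a_{m+1}$ be sufficiently large in terms of $d$. Then $G_m$ has an inverse branch $\chi_m$ which is univalent on a neighborhood of $\overline{D(0,d+2)}\setminus\cC_m$ of size depending only on $d$, and which satisfies
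\[
|\chi_m|\leq C_0\log d,\qquad\chi_m\circ\tau_m\circ\nu_m=\tau_{m+1}.
\]
If level $m$ has property $(k,d)$, then level $m+1$ has property $(k-c_0,C_0\log d)$.
\end{lemma}

\begin{proof}
Pass to a parabolic limit. Since $\e(U_m)$ avoids the orbit of $1$, the branches of $h^{-j}\circ\e$ which follow the passage of $\tau_{m+1}(-1)$ backwards extend to $U_m$. They omit $0$ and $1$, and they tend to $0$ on an open set. So they tend to $0$ locally uniformly, and they do so through the repelling petal. Composing with the repelling Fatou coordinate we obtain $\chi_m$ on all of $U_m$.

If the repelling coordinate of a point has very large positive or negative height, then its whole forward orbit stays close to $0$. Such an orbit does not meet $\e(U_m)$. Hence $\chi_m$ maps $U_m$ into a fixed horizontal strip. The bound for $\chi_m$ follows from the Schwarz lemma and the estimate for the hyperbolic diameter above. Univalence holds because $G_m$ is single-valued. For the last statement, use the displayed formula to extend $\tau_{m+1}$.
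\end{proof}

We fix $d$ with $C_0\log d\leq d$, and take $A$ so large that Lemma~\ref{l41} applies with this $d$ at all levels.

\begin{lemma}\label{l42}
For every $k$ there is a block of integers not less than $A$ such that level $m$ has property $(k,d)$ whenever this block of entries immediately precedes $a_m$.
\end{lemma}

\begin{proof}
Let $k'$ be large. By Proposition~\ref{p31}(d), a level with a sufficiently large entry has property $(k',e^{Ck'})$. If the following entries are large as well, then $O(\log k')$ applications of Lemma~\ref{l41} lead to property $(k'-O(\log k'),d)$.
\end{proof}

In the rest of this section we consider levels $m_0\leq m\leq M$ with property $(k_m,d)$, where $k_{m+1}=k_m-c_0$ and $k_M$ is large. Our next aim is to locate the orbit of $0$ under $E_m$. We do this by a contraction argument for paths, with a special treatment of the cusp at $0$.

Consider a piece of $\gamma+j$ which lies in $B+n$ with $n\in\Z$. By \eqref{4a}, the branch $\ph^\gamma$ on this piece is of one of three kinds:
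\begin{itemize}
\item $n=0$ and $\ph^\gamma\equiv\ph$; we call this the \emph{principal} case;
\item it is univalent in $D(n,\frac12)$ and omits $\Z$;
\item it takes its values in $T_m$ modulo $1$, or in the image of $T_m$ under a branch of some $E^{-i}$ on $U_m$.
\end{itemize}
In the last two cases the image of the piece is homotopic in $\Sigma$, with fixed endpoints, to a path of length at most a constant $c_1\geq1$. This follows from the Schwarz lemma, applied in $D(n,\frac12)$ or in $U_m$, since $T_m\subset\overline{D(0,d)}\setminus\cC_m$.

Choose a disk $B_1$ about $0$ whose boundary has hyperbolic distance at least $2c_1$ from $\partial B$. Let $\hat\ell(\gamma)$ be the length of the part of $\gamma$ outside $B_1+\Z$.

There is $\mu\in(\frac12,1)$ such that every branch $\ph^\gamma$ contracts the metric of $\Sigma$ by the factor $\mu$ outside $B_1+\Z$. Indeed, in a parabolic limit $\e\circ\ph^\gamma$ maps the universal cover of $\Sigma$ into $\cB\setminus\{1\}$. Since $\cB$ is simply connected and $0\notin\cB$, the complement of $\cB$ meets every circle about $0$. So the inclusion of $\cB\setminus\{1\}$ in $\C\setminus\{0,1\}$ is a uniform contraction outside $\psi(B_1)$. Thus $\mu$ does not depend on the bound for $\ell(\gamma)$, although the required size of $A$ does.

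Let $\Lambda$ be large, and let $R$ be large compared with $\Lambda$. A path $\gamma$ in $\Sigma$ starting in $\Hp(H_1)$ is called \emph{short} if
\begin{equation}\label{4c}
\ell(\gamma')+\Lambda\hat\ell(\gamma'')\leq R
\end{equation}
whenever $\gamma$ is divided into an initial part $\gamma'$ and a final part $\gamma''$ with $\hat\ell(\gamma'')\geq1$. A short path either has length at most $R+1$, or consists of a path of length at most $R$ followed by a path in $B+\Z$.

Let $\Gamma=\{\zeta\colon\Rea\zeta\leq0,\ |\zeta|\leq c_2(1+|\Rea\zeta|)\}$, where $c_2\geq4c_0$ is large in terms of $R$. We denote by $Q_m$ the set of points $y$ obtained by continuing $E_m^{-1}$ along a short path $\gamma$ such that
\begin{itemize}
\item either $\ell(\gamma)\leq R+1$,
\item or $\gamma$ ends in $B+\Z$, the branch on its last part is given by $\tau_m$, and $y\equiv\tau_m(\zeta)$ with $\zeta\in\Gamma$ and $|\zeta|<k_m$.
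\end{itemize}
For large $R$ we have $\cC_m\subset Q_m$.

\begin{lemma}\label{l43}
If $x\in Q_{m+1}$, then the passage of $x$ lies in $Q_m$.
\end{lemma}

\begin{proof}
Let $\gamma$ be the path belonging to $x$, with endpoint $w$, and let $y=\ph^\gamma(w+j-1)$. We may assume that $|\Rea\gamma(0)|\leq 1$. We may also assume that $j$ and the height of $\gamma(0)$ are bounded, since otherwise $y\in\Hp(H_1)$. The point $y$ is obtained by continuing $E^{-1}$ along $\ph^\gamma(\gamma+j)$, preceded by the image of a vertical segment. This initial piece has length at most a constant $c_3$, independent of $\Lambda$ and $R$.

An \emph{excursion} is a maximal piece of $\gamma+j$ in $B+\Z$ which meets $B_1+\Z$. It has $\hat\ell\geq2c_1$. Replace the image of each non-principal excursion by a homotopic path of length at most $c_1$. This is possible also for a final excursion of unbounded length, since then $x\equiv\tau_{m+1}(\zeta)$ and the passage is given by Lemma~\ref{l41}. Call the resulting path $\gamma^*$. Since $\ph(B_1)\subset B_1$, going from $\gamma$ to $\gamma^*$ multiplies $\hat\ell$ by at most $\mu$, apart from the initial piece.

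We check \eqref{4c} for $\gamma^*$. If the division point lies in the initial piece, the left side is at most $c_3+\Lambda c_3+\mu R\leq R$. Otherwise it corresponds to a division $\gamma'$, $\gamma''$ of $\gamma$. If it lies in a replaced excursion, we divide $\gamma$ at the beginning of that excursion. Then $\hat\ell(\gamma'')\geq1$, and the left side for $\gamma^*$ is at most
\[
c_3+\ell(\gamma')+1+c_1+\Lambda\mu\hat\ell(\gamma'')\leq R+c_3+1+c_1-\Lambda(1-\mu)\leq R.
\]
Here the term $1$ allows for the error in passing from the parabolic limit. Thus $\gamma^*$ is short.

If $\ell(\gamma^*)>R+1$, then $\gamma^*$ ends in $B+\Z$. Hence we are in the principal case at the endpoint, and $y\equiv\tau_m(\zeta^*)$. If $\ell(\gamma)\leq R+1$, then $|\zeta^*|\leq c_2$ by \eqref{4a}. Otherwise $\zeta^*=\nu_m(\zeta)$ with $\zeta\in\Gamma$ and $|\zeta|<k_{m+1}$. By \eqref{4b} we then have $\zeta^*\in\Gamma$ and $|\zeta^*|<k_m$.
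\end{proof}

Let $P_M=\Z$. For $m<M$ let $P_m$ be the orbit of $0$ under $E_m$, taken modulo $1$, up to the point $\ph_{m+1}(p+l)$. Here $p$ is the last point of $P_{m+1}$ and $\Rea(p+l)$ is about $a_{m+1}/2$. The set $P_m$ consists of points of $\cC_m$ and of passages of points of $P_{m+1}$. Hence $P_m\subset Q_m$.

Up to time $2q_M$, the singular orbit of $f$ runs through the points $\Psi_m(p+l)$ with $p\in P_m$ and $C<\Rea(p+l)<a_m-N-1$. It takes $O(q_m)$ iterates to get from the right end of $\Pi_m$ to the left end. As in \eqref{3b} we find $N_1$ such that
\begin{equation}\label{4d}
v_s=\Psi_m(w),\quad s\leq q_M,\quad\Rea w<a_m-N_1\quad\Longrightarrow\quad w\in P_m.
\end{equation}

Let $V_m(\rho)$ be the set of values of $E_m^{-1}$ along paths of length at most $\rho$ starting in $\Hp(H_1)$. It is connected. By Koebe's theorems, $V_m(\rho+1)$ contains a neighborhood of $V_m(\rho)$ whose size depends only on $\rho$. We have
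\begin{equation}\label{4e}
Q_m\subset V_m(R+1)\cup(\tau_m(\Gamma)+\Z).
\end{equation}

\begin{lemma}\label{l44}
For $m>m_0$ we have $\dist(T_m,T_m+n)\geq c$ for all integers $n\neq0$. For each $\rho$ there is $k(\rho)$ such that, if $A$ is large, $\tau_m(\zeta)\notin V_m(\rho)$ for $|\zeta|\geq k(\rho)$.
\end{lemma}

\begin{proof}
We prove this for level $m+1$. Let $x,x'\in T_{m+1}$ and $1\leq n\leq2d+1$. The point $y=G_m(x'-n)$ is the image of $G_m(x')\in T_m$ under a branch of $E^{-n}$ on $U_m$. So $E$ is uniformly Lipschitz near $y$, as is $G_m$ near $x$. We have $E(G_m(x))\in B$. On the other hand $E(y)\notin D(0,2r_0)$, because otherwise $E^n(y)$ would lie in $\cC_m$. Hence $|x-(x'-n)|\geq c$.

If $x=\tau_{m+1}(\zeta)\in V_{m+1}(\rho)$, then \eqref{4a} shows that $\tau_m(\nu_m(\zeta))=G_m(x)=\tau_m(\zeta')$ with $\zeta'$ bounded in terms of $\rho$. As $\tau_m$ is univalent, $\zeta$ is bounded too.
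\end{proof}

Choose $k'>\max\{3c_2,k(R+1)\}+1$. Then choose $\rho_0\geq R+1$ such that $\tau_m(\zeta)\in V_m(\rho_0)$ for $|\zeta|\leq k'$, and put $k''=k(\rho_0+1)$. By Lemma~\ref{l44} there is $\delta\in(0,\frac12)$ such that the \emph{tail} $\tau_m(\{|\zeta|\geq k''\})$ has distance at least $3\delta$ from
\[
V_m(\rho_0)\cup\bigcup_{n\neq0}(T_m+n).
\]
Let $W_m$ be the closed $\delta$-neighborhood of the tail, together with the bounded components of its complement. The displayed set is connected and unbounded, so it has distance at least $2\delta$ from $W_m$.

\begin{lemma}\label{l45}
There is a constant $c_4$ such that for every $\eps>0$ there exists $j^*$ with the following property. If $m-j^*>m_0$ and $k_m>4c_4j^*$, then for some $j\leq j^*$ the map $\chi^j=\chi_{m-1}\circ\dots\circ\chi_{m-j}$ is defined on
\[
W_{m-j}\setminus\tau_{m-j}(\{|\zeta|\leq2c_4j\}),
\]
and the image has diameter less than $\eps$. This image contains $\tau_m(\zeta)$ for $|\zeta|\geq3c_4j^*$.
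\end{lemma}

\begin{proof}
Write $\tau=\tau_{m-j}$ and $W=W_{m-j}$, and let $\nu^j$ denote the corresponding composition of the maps $\nu_i$. By Lemma~\ref{l43}, $\chi_i$ maps $\overline{D(0,d+2)}\setminus Q_i$ into $\overline{D(0,d)}\setminus Q_{i+1}$. So $\chi^j$ is defined on $\overline{D(0,d+2)}\setminus Q_{m-j}$. If $c_4\geq 2c_0$ is large, then every $\zeta\in\Gamma$ with $|\zeta|>c_4j$ lies in the image of $\nu^j$. Hence $\chi^j$ is also defined at $\tau(\zeta)$ for these $\zeta$. It is injective and bounded by $d$. The last statement of the lemma follows from \eqref{4b}.

For $k''\leq j\leq j^*$ let $b_j$ and $b_j'$ be the areas of the images under $\chi^j\circ\tau$ of
\[
\{|\Rea\zeta+1|<\tfrac18,\ k'-1<|\zeta|<3c_4j\}\quad\text{and}\quad\{\Rea\zeta<0,\ c_4j<|\zeta|<2c_4j\}.
\]
If points $\zeta$ and $\zeta'$ belonging to indices $j<j'$ have the same image, then $\zeta'=\nu^{j'-j}(\zeta)$. By \eqref{4b}, the images of the first sets are therefore pairwise disjoint. Those of the second sets are disjoint when $j'\geq4j$. Thus $\sum_j(b_j+b_j'/j)\leq C$. Given $\eta>0$, if $j^*$ is large there is hence an index $j$ with $jb_j+b_j'<\eta^2$.

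By the Cauchy--Schwarz inequality there is $\rho\in(c_4j,2c_4j)$ such that the image of the arc $|\zeta|=\rho$ has length at most $C\eta$. Let $Z=\{\Rea\zeta\leq-1,\ |\zeta|\leq\rho\}$. By Koebe's theorem and the same inequality, the images of the two segments $\{\Rea\zeta=-1,\ k'\leq|\zeta|\leq\rho\}$ have length at most $C\sqrt{jb_j}\leq C\eta$. Moreover, $|(\chi^j\circ\tau)'|\leq C\eta$ on these segments.

The boundary of $W\setminus\tau(Z)$ consists of points on the $\tau$-images of this arc and these segments, and of the set $\partial W\setminus\tau(Z)$. The latter set has distance at least $c$ from $Q_{m-j}$. Indeed, by \eqref{4e} and the choice of $\delta$, only the points $\tau(\zeta)$ with $\zeta\in\Gamma$ and $k'\leq|\zeta|\leq k''$ could be close to it. They satisfy $\Rea\zeta\leq-2$, and so they lie well inside $\tau(Z)$.

Now $\partial W$ is connected and meets $\tau(Z)$. So each component of $\partial W\setminus\tau(Z)$ accumulates at a point $\tau(\zeta)$ with $\Rea\zeta=-1$ and $k'\leq|\zeta|\leq k''$. The component is covered by a bounded number of disks on whose doubles $\chi^j$ is univalent. By Koebe's theorem its image has diameter at most $C\eta$. Thus the image of the boundary of $W\setminus\tau(Z)$ has diameter at most $C\eta$, and the maximum principle completes the proof.
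\end{proof}

\section{An area estimate}\label{sec5}

Let $\theta$ be admissible, with $a_m=A$ for all $m>n$. We put
\[
\cT(\theta,n)=\bigcup_{m\geq n}\Psi_m\big(\{w\in\Pi_m\colon H<\Ima w<a_n\beta_n/\beta_m\}\big).
\]
Let $X$ be the set of points whose forward orbit does not meet $\cT(\theta,n)$. By Lemma~\ref{l32}(c) and Proposition~\ref{p31}(a), the orbit of a point in the $m$-th set of the union later meets the next one. So $X$ is completely invariant. The sets $X_m=\Psi_m^{-1}(X)+\Z$ are therefore completely invariant under $E_m$ and $E_m^-$, and $w\in X_m$ if and only if $\ph_m(w)\in X_{m-1}$.

\begin{prop}\label{p51}
If $A$ is large, then for every $\eps>0$ there are a block $\mathbf w$ of integers not less than $A$ and a number $b$ with the following property. Let $\theta$ be admissible, let $\mathbf w$ immediately precede $a_n$, let $a_n\geq b$, and let $a_m=A$ for $m>n$. Then $X_n$ has area less than $\eps$ in every unit square contained in $\{|\Ima w|<a_n\}$.
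\end{prop}

For the proof, consider any sequence $(\theta_i)$ of such numbers in which $a_n\geq i$, and in which $a_n$ is preceded by the block of Lemma~\ref{l42} for $k=i^2$, followed by $i$ entries equal to $A$. It suffices to show that, along a subsequence, the areas in question tend to $0$ uniformly. We renumber the levels so that $n=0$, and apply section~\ref{sec4} with $m_0=-i$ and $M=i$.

We pass to a subsequence along which, for each $m\in\Z$, the maps and sets of sections~\ref{sec3} and~\ref{sec4} converge. Sets converge in the Hausdorff sense. We keep the same names for the limits. Since $a_0\to\infty$, the limit of $\Omega_0$ consists of two sectors, with coordinates $w$ and $w-a_0$. We may also assume that the characteristic functions of $X_m$ converge weak-$*$ to functions $g_m$. Almost everywhere we have
\begin{equation}\label{5a}
g_m\circ E_m=g_m,\qquad g_m\circ E_m^-=g_m,\qquad g_{m-1}\circ\ph_m=g_m.
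\end{equation}
Our aim is to show that $g_0=0$ almost everywhere.

The limit $\tau_m$ is univalent on the whole half-plane. By Lemma~\ref{l45}, $\tau_m(\zeta)$ tends to a point $\kappa_m$ as $\zeta\to\infty$, at a uniform rate. We have $\chi_{m-1}(\kappa_{m-1})=\kappa_m$.

\begin{lemma}\label{l52}
There are an annulus $\cA=\{r\leq|w|\leq r_0/2\}$ and an integer $j_1$ with the following properties. For every $m$, the function $g_m$ vanishes on a subset of $\cA$ of area at least $c(A)>0$. For large $i$, the annulus $\cA$ at level $m$ contains a point whose images under $\Psi_m$ are mapped to the singular orbit of $f$ by $O(q_{m+j_1+1})$ iterates.
\end{lemma}

\begin{proof}
For $m\geq0$ we have $g_m=0$ above height $H$. By Lemma~\ref{l23}(b), the image of $\{\Rea w>N,\ \Ima w>H\}$ under $\ph_0$ contains a vertical strip of width $\frac16$ above height $H$. So $g_{-1}$ vanishes on this strip and its integer translates. For $m<-1$ we map a disk of radius $1$ at height $H+1$ to level $-1$ by Lemma~\ref{l32}(c) and apply Koebe's theorems. In all cases, $g_m$ vanishes on a subset of $D(0,H+3)$ of area at least $c$.

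Write $w^*$ for the integer translate of $w$ with $-\frac12\leq\Rea w^*<\frac12$. The maps $w\mapsto\ph(w^*+1)$ and $w\mapsto\ph(w^*)$ lead from one level to the previous one. They preserve the zero sets of the $g_m$ and are injective modulo~$1$. By \eqref{2a},
\[
|\ph(w^*+1)|\leq\tfrac34|w|+\tfrac34,\qquad|\ph(w^*)|\leq\tfrac34|w|.
\]
Applying the first map a number of times depending only on $A$, we get into $D(0,4)\setminus(B+\Z)$. Applying the second map $j_1$ times, where $4(\frac34)^{j_1}\leq r_0/2$, we get into a fixed annulus $\cA$. This gives the first claim. For the second, apply these last $j_1$ maps to $\ph_{m+j_1+1}(1)$.
\end{proof}

Put $c_5=c_0(j_1+3)$ and $T_m'=\tau_m(\{\Rea\zeta\leq-c_5\})$. Choose $\rho_1>R+2$ such that $V_m(\rho_1-1)$ contains $\Hp(H_0)$ and all $\tau_m(\zeta)$ with $|\zeta|\leq k''+c_2(c_5+2)$. Let $\widehat V_m$ be the union of $V_m(\rho_1)$ and of all points which it separates from $-i\infty$. We use the same symbol for the limit as $i\to\infty$.

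Each added point is surrounded by a closed curve of bounded diameter in $V_m(\rho_1+1)$. Apply the argument principle to the iterate of $f$ in the definition of $E_m$. It follows that $E_m$ is holomorphic and uniformly Lipschitz on a neighborhood of $\widehat V_m$ of fixed size. Since $E_m$ takes the same value at all points $\tau_m(-1+2\pi in)$, we have $\dist(\kappa_m,\widehat V_m)\geq c$.

We now choose a small $\delta_1>0$, assume that $H^->d+1$, and take a large $N_2$. A \emph{state} is a pair $(m,y)$, with $y$ taken modulo $1$. Its successor is given by the first of the following rules which applies.
\begin{enumerate}
\item[(S1)] If $y\equiv\ph_{m+1}(w)\in D(0,r_0)$ with $|w|<\frac14$, go to $(m+1,w)$.
\item[(S2)] If $y\equiv\ph_{m+1}(w)$ with $w\in\Omega_{m+1}$ and $\Rea w<a_{m+1}-N_2-2$, go to $(m+1,w)$ for one such $w$.
\item[(S3)] If $\Ima y<-H^-$, go to $(m,E_m^-(y))$.
\item[(S4)] If $y\in\widehat V_m\cup(T_m'+\Z)$, go to $(m,E_m(y))$.
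\item[(S5)] If $y\in D(\kappa_m,\delta_1)$ modulo $1$, go to $(m-1,G_{m-1}(y))$.
\item[(S6)] Otherwise go to $(m-1,\ph_m(y+l))$, where the integer $l$ satisfies $-3\leq\Rea(y+l)-(a_m-N)<-2$.
\end{enumerate}
For finite $i$ we represent $(m,y)$ by the point $\Psi_m(y+l)$ with $0\leq\Rea(y+l)-(a_m-N_2)<1$. By Proposition~\ref{p31}(a), each step is then locally the limit of a forward iterate of $f_{\theta_i}$. Each step is locally univalent.

Start with a state $(0,y_0)$. Excluding countably many $y_0$, we may assume that no later state is an integer, a point $\kappa_m$, or a point corresponding to the fixed point $\sigma$.

A state $(m,y)$ in this sequence is called \emph{good} if there is a chain of at most $C$ disks of radius $1/C$, the first centered at $y$, with the following properties.
\begin{enumerate}
\item[(i)] The closures of the doubled disks do not meet $P_m$, and their real parts differ from $\Rea y$ by less than $N_2-N_1-1$.
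\item[(ii)] The function $g_m$ vanishes on a subset of the chain of area at least $1/C$.
\item[(iii)] One disk is centered at a \emph{marked} point. By this we mean a limit of points which, for finite $i$, are mapped to the singular orbit during a fixed finite number of further steps of the sequence.
\end{enumerate}
Here $C$ may depend on $A$, but not on the state. We also allow the chain to be taken in the coordinate $\zeta=\tau_m^{-1}(y)$.

\begin{lemma}\label{l53}
For suitable $\delta_1$, $N_2$, $N_3$ and large $A$, the following states are good:
\begin{enumerate}
\item[(a)] a state to which \textup{(S6)} is applied, and the last state in a run of states to which \textup{(S3)} is applied;
\item[(b)] a state in $T_m'$ which is reached by \textup{(S5)};
\item[(c)] a state from which \textup{(S4)} is applied $N_3$ times in succession.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We first join $y$ to the line $\Ima w=-H^--1$ by a chain avoiding $Q_m$. This is clear for (S3), so consider (S6). Let $K$ be the limit of the sets
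\[
V_m(R+1)\cup\big(\tau_m(\Gamma\cap\{|\zeta|\leq k''\})+\Z\big),
\]
and let $K'=\tau_m(\Gamma\cap\{|\zeta|\geq k''\})\cup\{\kappa_m\}$. By \eqref{4e} we have $Q_m\subset K\cup(K'+\Z)$. Since (S4) and (S5) do not apply, $y$ has distance at least $c$ from this set. Moreover, a neighborhood of $K$ of fixed size does not separate $y$ from $-i\infty$.

By Lemma~\ref{l44}, $\e(K')$ is a closed topological disk which meets the compact set $\e(K)\cup\{0\}$ in an arc. By Janiszewski's theorem, the union of these two sets does not separate $\e(y)$ from $\infty$. This gives a chain. All properties just used are uniform. They are thus preserved in the limit of any sequence of such configurations, even if $A$ varies. So the chain can be chosen with bounds independent of $A$ and $N_2$.

We prolong the chain by continuing $(E_m^-)^{-1}$ along paths leading to $\cA+n$ and to $E_m(0)+n$, where the integer $n$ exceeds $\Rea y$ by a large constant. This part lies in the domain of $E_m^-$, and so it avoids $Q_m$. Property (ii) follows from Lemma~\ref{l52} and \eqref{5a}.

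Let $x$ be the point with $E_m^-(x)=E_m(0)+n$. By Proposition~\ref{p31}(a) and the choice of $n$, the orbit of $x$ has reached the singular orbit when that of $y$ arrives at real part $a_m-N-3$. This happens during the next step, so $x$ is marked. The horizontal extent of the whole chain is independent of $N_2$. We now fix $N_2$ so that (i) holds, and so that (S5) is a forward iterate.

(b) Write $y=\tau_m(\zeta)$. The previous state $\chi_m(y)$ is not in $T_{m+1}'$. Hence $\Rea\zeta\geq-c_5-c_0$ by \eqref{4b}. Since $|y-\kappa_m|\leq C\delta_1$, the number $|\zeta|$ is as large as we please if $\delta_1$ is small. By Lemma~\ref{l44} and \eqref{4e}, the image of a large disk about $\zeta$, intersected with the half-plane, avoids $Q_m$.

In it we take a chain covering a rectangle which $r_0e^\zeta$ maps onto $\cA$. Lemma~\ref{l52} gives (ii). The next step is (S4), and by the choice of $c_5$ it is followed by at least $j_1+2$ steps (S1). So Lemma~\ref{l52} also provides a marked point.

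(c) Let $H_2\geq H_1$ be given by Lemma~\ref{l32}(a) for $N'=N_2+2$. The points $E_m^j(y)$ with $0\leq j<N_3$ have height less than $H_2$, since (S2) does not apply. Points of $T_m'$, and points near $\ph_{m+1}([0,a_{m+1}/2])+\Z$, reach this height in a bounded number of steps. So for $j\leq N_3-C$ our points lie in $\widehat V_m$, at a definite distance from this curve and its translates.

Every point of $P_m$ reaches height $H_2+1$ in a bounded number of steps, and $E_m$ is uniformly Lipschitz near $\widehat V_m$. Hence $\dist(y,P_m)\geq4\eta$, with $\eta>0$ independent of $N_3$.

Now pass to a parabolic limit $h\colon U\to\C$, and let $U^*=\C\setminus(\{0\}\cup\psi([0,\infty)))$. Then $h^{-1}(U^*)$ is a proper subset of $U^*$, and it covers $U^*$. Our points lie in a compact subset of $h^{-1}(U^*)$ independent of $N_3$. Here we use that, by the covering property, $h$ has no zero-free continuation beyond $U$. On this compact set $h$ expands the hyperbolic metric of $U^*$ uniformly.

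Let $j=N_3-C$. The point $E_m^j(y)$ can be joined, by a path of bounded hyperbolic length in $U^*$, to a chain in the domain of $E_m^-$ as in (a). If first $N_3$ and then $A$ is large, the branch of $E_m^{-j}$ maps this chain into $D(y,\eta)$. This gives (ii). It also gives (iii), since further steps (S4) follow.
\end{proof}

\begin{lemma}\label{l54}
There are $c>0$ and arbitrarily small $s>0$ such that $g_0$ vanishes on a subset of $D(y_0,s)$ of area at least $cs^2$.
\end{lemma}

\begin{proof}
Suppose first that there are infinitely many good states. Select a sequence of them so sparse that the marked point of each has reached the singular orbit before the next one occurs. Let $\Theta_j$ be the composition of the steps leading from $y_0$ to the $j$-th of them, followed by $\tau_m^{-1}$ in case (b). Put $s_j=1/|\Theta_j'(y_0)|$.

For any finite number of indices $j$, take $i$ large. Normalize the plane of $f_{\theta_i}$ by an affine map so that the chart of level $0$ fixes $y_0$ and has derivative $1$ there. By (i) and \eqref{4d}, the inverse branch of the iterate corresponding to $\Theta_j$ continues along the chain. It is univalent on the doubled disks. By Koebe's theorems, the image of the chain lies in $D(y_0,Cs_j)$. It contains disks of radius $cs_j$ about $y_0$ and about the image $x_j$ of the marked point.

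For $j'>j$, the iterate corresponding to $\Theta_{j'}$ maps $x_j$ to a point $v_s$ with $s\leq q_M$. So $x_j$ is not in the image of the $j'$-th chain. Therefore
\[
|x_j-y_0|\geq cs_{j'}\quad\text{and}\quad|x_j-x_{j'}|\geq cs_{j'}.
\]
The first inequality shows that $(s_j)$ is bounded. The second then shows that $s_j\to0$.

For large $j$ the image of the chain thus lies in the chart of level $0$. By Vitali's theorem, the inverse branches converge as $i\to\infty$ to a continuation of $\Theta_j^{-1}$. Since $X$ is completely invariant, this continuation takes the zero set of $g_m$ to that of $g_0$. The conclusion follows from (ii).

Suppose now that there are only finitely many good states. By Lemmas~\ref{l33} and~\ref{l53}(a), the rules (S3) and (S6) are used only finitely often.

A run of steps (S5) cannot be infinite. For otherwise none of its states lies in the image of $\tau_m$, since by \eqref{4b} a later one would lie in $T_m'$. All of them lie in $W_m$, and so Lemma~\ref{l45} shows that the first is $\kappa_m$, which we have excluded. A finite run ends close to $\kappa_m$, hence outside $\widehat V_m$. It thus ends with a state of type (a) or (b). So (S5) too is used only finitely often.

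From some point on, therefore, only (S1), (S2) and (S4) occur, and (S4) occurs fewer than $N_3$ times in succession. The levels tend to $\infty$. If a state of level $m\geq0$ has height greater than $H$, then $g_0=0$ near $y_0$. We may thus assume that the heights lie between $-H^-$ and $H$. If only (S1) occurred from some state on, that state would be $0$, by \eqref{2a}. Hence infinitely many levels $m$ are entered at a state $y$ with $\dist(y,\Z)\geq r_0$.

For such a state, consider the first time at which the orbit is at $\Psi_m(y+l)$ with $\Rea(y+l)\geq2N$. For large $m$ this time is at most $C(N_3+N+H)q_m\leq q_{m+1}/10$. Take a chain in $\Sigma$, of horizontal extent at most $3$, which joins $y$ to a point of height $H+1$ and to a translate of $E_m(0)$. The latter point is marked. The first part of the proof applies to these chains, with \eqref{3b} in place of \eqref{4d}.
\end{proof}

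\begin{proof}[Proof of Proposition~\ref{p51}]
By Lemma~\ref{l54} and the Lebesgue density theorem, $g_0=0$ almost everywhere. So the area of $X_0$ modulo $1$, in any fixed horizontal strip, tends to $0$ as $i\to\infty$. The set $X_0$ has no points of height between $H$ and $a_0$. By Lemma~\ref{l33}, a unit square below height $-H^-$ is mapped by an iterate of $E_0^-$ into a fixed horizontal strip. This iterate is injective modulo $1$. Its derivative is bounded above and below, since $(E_0^-)'(w)=1+O(e^{2\pi\Ima w})$. The proposition follows.
\end{proof}

\section{Proof of Theorem~\ref{thm2}}\label{sec6}

We fix $A$ as in Proposition~\ref{p51}. For admissible $\theta$ put
\[
\cS(\theta,n)=\Psi_n(\{w\in\Pi_n\colon|\Ima w|<a_n\}).
\]
We construct admissible numbers $\theta_k$, integers $n_0<n_1<\cdots$ and compact sets $Y_0\supset Y_1\supset\cdots$ with the following properties:
\begin{itemize}
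\item the entries of $\theta_k$ after position $n_k$ are equal to $A$;
\item $\area Y_k>\frac12\area Y_0>0$;
\item the $f_{\theta_k}$-orbit of every point of $Y_k$ meets both $\cS(\theta_k,n_k)$ and $\cT(\theta_k,n_k)$.
\end{itemize}

Let $\theta_0$ have the given initial entries, followed by entries $A$, and let $n_0$ be the position of one of the latter. For $Y_0$ we take a closed disk in the image of $\{H<\Ima w<A\}$ under $\Psi_{n_0}$.

Suppose that $\theta_k$, $n=n_k$ and $Y_k$ have been found. Cover $Y_k$ by finitely many disks $\Delta_j$ with the following property. For some $t$ and some $m\geq n$, the map $\Psi_m^{-1}\circ f^t$ is univalent near the closure of the double of $\Delta_j$, and it takes this set into a closed disk of radius at most $1$ contained in $\{H<\Ima w<a_n\beta_n/\beta_m\}$.

For fixed $m$, the map $\Psi_m$ depends continuously on $\theta$. So this property persists for every admissible $\theta$ which has the same entries as $\theta_k$ up to position $n+p$, provided $p$ is large. The same is true of the property that the orbits of the points of $Y_k$ meet $\cS(\theta,n)$.

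Let $\eps>0$, and take $\mathbf w$ and $b$ from Proposition~\ref{p51}. The entries of $\theta_{k+1}$ are those of $\theta_k$ up to position $n+p$, then the block $\mathbf w$, then
\[
a_{n'}=\lceil\exp(30q_{n'}/q_n)\rceil
\]
at position $n'=n_{k+1}$, and then entries $A$. We take $p$ so large that $a_{n'}\geq b$, that Lemma~\ref{l32}(c) applies from each of our levels $m$ to level $n'-1$, and that
\begin{equation}\label{6a}
\sum_{n+p<m<n'}\frac{\log a_m}{q_m}\leq2^{-k}.
\end{equation}

By Lemma~\ref{l32}(c), the double of $\Delta_j$ is mapped univalently to level $n'-1$. The derivative and the heights are as large as we please if $p$ is large. By \eqref{3a}, the heights are at most
\[
\frac{a_n\beta_n}{\beta_{n'-1}}\leq\frac{2\beta_{n-1}}{\beta_{n'-1}}\leq\frac{4q_{n'}}{q_n}.
\]
Thus Lemma~\ref{l32}(b) applies to every unit square meeting the image. In particular, the orbit of each point of $\Delta_j$ meets $\cS(\theta_{k+1},n')$.

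Let $X$ be the set of section~\ref{sec5} for $\theta_{k+1}$ and $n'$. By Proposition~\ref{p51} and Lemma~\ref{l32}(b), the set $X_{n'-1}$ has area at most $C\eps$ in each of these squares. Koebe's distortion theorem gives
\[
\area(X\cap\Delta_j)\leq C\eps\area\Delta_j,
\]
with $C$ independent of $\eps$ and $p$. The disks $\Delta_j$ were chosen before $\eps$. So, for small $\eps$, there is a compact set $Y_{k+1}\subset Y_k\setminus X$ with $\area Y_{k+1}>\frac12\area Y_0$. This completes the construction.

Let $\theta=\lim\theta_k$, $f=f_\theta$ and $Y=\bigcap_kY_k$. Then $Y$ has positive area, and the orbit of each point of $Y$ meets $\cS(\theta,n_k)$ for every $k$. Since any large $p$ may be taken at each step, we obtain uncountably many numbers $\theta$.

We have $(\log a_{n_{k+1}})/q_{n_{k+1}}\leq31/q_{n_k}$. Together with \eqref{6a} this gives
\[
\sum_m\frac{\log q_{m+1}}{q_m}<\infty.
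\]
The distance from $q_m\theta$ to $\Z$ is $\beta_m$. By \eqref{3a}, $q_m$ is therefore a denominator in the regular continued fraction of $\theta$, and the next such denominator is at least $q_{m+1}/4$. Thus $\theta$ satisfies Brjuno's condition, and $f$ has a Siegel disk at~$0$ by~\cite{Br}. Since $f$ has only one singular value, $F(f)$ consists of this disk and its preimages, and the singular orbit lies in $J(f)$; see \cite{BR,EL}.

It remains to show that $Y\subset J(f)$. Suppose that $z\in Y\cap F(f)$. Then the orbit of $z$ is bounded and has a positive distance $\eta$ from $J(f)$. Let $n=n_k$.

The orbit contains a point $\Psi_n(w)$ with $|\Ima w|<a_n$. If $|\Ima w|>H_0$, then by Proposition~\ref{p31}(a) it also contains such a point with $\Rea w$ near $a_n/2$ and $|\Ima w|\leq a_n+C$. In either case $w$ is at bounded hyperbolic distance, in the strip $N<\Rea w<a_n-N$, from an integer $l\in\Pi_n$. The proof of Proposition~\ref{p31}(b) shows, after an initial enlargement of $N$ by $2$, that the maps $f^t\circ\Psi_n$ with $0\leq t<q_n$ are univalent on this strip and have disjoint images.

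Now $f^t(\Psi_n(l))\in J(f)$, so this point has distance at least $\eta$ from $f^t(\Psi_n(w))$. By Koebe's theorems, each of the $q_n$ disjoint images contains a disk of radius $c\eta$ centered on the orbit of $z$. Since this orbit is bounded and $q_{n_k}\to\infty$, we have a contradiction. Hence $Y\subset J(f)$.\qed

\end{document}
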